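\documentclass[11pt]{amsart}

\usepackage{fullpage, amsmath, amssymb, mathrsfs, stmaryrd}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\def\bA{\mathbb{A}}
\def\bC{\mathbb{C}}
\def\bN{\mathbb{N}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cL{\mathscr{L}}
\def\sX{\mathscr{X}}
\def\fb{\mathfrak{b}}
\def\al{\alpha}
\def\lam{\lambda}
\def\eps{\epsilon}
\def\ol{\overline}
\def\wh{\widehat}
\def\noi{\noindent}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ev}{ev}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
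\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\subs}[1]{\par\medskip\refstepcounter{thm}\noindent{\bf \thethm. #1}\ }

\begin{document}

\title{On the embedded Nash problem in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the irreducible components of the contact loci of a hypersurface in a smooth complex variety of any dimension. The answer is in terms of trees of covering families of rational curves on the strata of a log resolution. One resolution and finitely many trees suffice for all orders of contact. The resolution cannot be prescribed: there are isolated singularities in $\bC^4$ with log resolutions having the same exceptional fiber, normal bundles included, and with different numbers of components in their contact loci.
\end{abstract}

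\maketitle

\section{Introduction}

We describe the irreducible components of contact loci by means of rational curves on log resolutions. We start with the problem and with the general result that we sharpen.

\subs{The embedded Nash problem.}
Let $D$ be a non-zero effective divisor on a smooth complex variety $X$. The arcs in $X$ that meet $D$ with a given order $m$ form the $m$-contact locus. Ein-Lazarsfeld-Musta\c{t}\u{a} \cite{ELM} attached a divisorial valuation to each of its irreducible components and asked which valuations arise. These are the {\it contact valuations}, and describing them in terms of log resolutions is the embedded Nash problem. They are known to lie between the {\it dlt valuations}, which appear on minimal models of $(X,D)$, and the {\it essential valuations}, which appear on all $m$-separating log resolutions:

\begin{thm}\label{thmOld} (Budur-de la Bodega-de Lorenzo Poza-Fern\'andez de Bobadilla-Pe\l ka \cite[Theorems 1.13, 1.22]{B+})

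(i) If $D$ is reduced, then for every $m\ge1$
$$
\{\text{dlt }m\text{-valuations}\}\subset\{\text{contact }m\text{-valuations}\}\subset\{\text{essential }m\text{-valuations}\}.
$$

(ii) For a unibranch plane curve, the contact $m$-valuations can be read from the resolution graph.
\end{thm}

\noi
Part (i) is the embedded counterpart of a theorem of de Fernex-Docampo \cite{dFD}. Both inclusions can be strict, already for plane curves.

\subs{Trees of rational curves.}
Our first main result replaces the two inclusions by an equality, for every $D$ and in every dimension. Take the resolution graph of an auxiliary plane curve, and label its vertices by monomial valuations on a log resolution $Y$ of $(X,D)$. At each vertex the labels single out a stratum of $Y$, and they prescribe degrees and tangencies for rational curves in that stratum. We call the labelled graph a {\it free tree} if each stratum so obtained is covered by the prescribed curves. The condition is checked one vertex at a time: the curves are not required to meet or to be smoothable. We show that a valuation fails to be a contact valuation exactly when, on some log resolution, a free tree leads from it to another valuation with the same order along $D$. Moreover, a single resolution and finitely many trees settle all $m$ at once.

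Our second main result is that, from dimension four on, this resolution cannot be chosen in advance. The whole exceptional fiber of a given log resolution, with all the curves on it and all its normal bundles, does not determine the contact valuations. Neither does the embedded topological type. So Theorem \ref{thmOld} (ii) has no direct analog in these dimensions. The precise statements are in \ref{subsDet}.

\subs{Previous work.}
The embedded Nash problem has been solved for invariant ideals on toric varieties by Ishii \cite{Is-t}, for hyperplane arrangements by Budur-Tue \cite{BT}, for reduced plane curves by de la Bodega-de Lorenzo Poza \cite{BL}, for curves on singular surfaces by de la Bodega \cite{dlB}, and for semihomogeneous singularities by de Lorenzo Poza-Huang \cite{LH}. The {\it generalized Nash problem} of \cite{Is} asks for all inclusions between maximal divisorial sets. In the plane it was shown to be combinatorial in \cite{FPP}, following the topological approach of \cite{FdB}. Jet schemes in families with a simultaneous embedded resolution were studied by Leyton-\'Alvarez \cite{LA}.

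Rational curves have long been present in the classical Nash problem. Ishii-Koll\'ar \cite{IK} built wedges out of free lines on an exceptional divisor, see also \cite[\S 7]{dF}. In the other direction, Lejeune-Jalabert-Reguera \cite{LR} proved that a divisor missed by the Nash map is uniruled. Intersection numbers on a resolved wedge are used in \cite{FP, dFD, B+}.

Our construction of wedges is a logarithmic version, in the sense of \cite{Ka}, of the smoothing of trees of free curves \cite[II.7]{K96}. The labelled graphs are close to the tropical types of \cite{GS}. The converse rests on the weak toroidalization theorem of Abramovich-Karu \cite{AK, ADK}. To compare different orders of contact we let two marked points collide, as in Kapranov-Vasserot \cite{KV} and in the fusion product of Budur \cite{Bu}.

\subs{The results in detail.}\label{subsDet}
Let $X$ be a smooth complex variety of dimension $n$, with arc space $\cL(X)$ and truncations $\pi_l:\cL(X)\to\cL_l(X)$. Let $D\ne0$ be an effective divisor, not necessarily reduced, and let $\Sigma$ be a non-empty closed subset of its support. For $m\ge1$ put
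$$
\sX_m=\sX_m(X,D,\Sigma)=\{\gamma\in\cL(X)\mid \gamma(0)\in\Sigma,\ \ord_\gamma D=m\}.
$$

\begin{defn}
A {\it divisorial valuation} is a valuation $v=q\ord_E$, where $q\ge1$ is an integer and $E$ is a prime divisor over $X$. Its {\it maximal divisorial set} $C(v)\subset\cL(X)$ is the closure of the image of the set of arcs with order $q$ along $E$, on a smooth birational model on which $E$ is a smooth divisor. It is an irreducible cylinder and it determines $v$, see \cite{ELM,Is}.

We call $v$ an {\it $m$-valuation} if $v(D)=m$ and its center lies in $\Sigma$. It is a {\it contact $m$-valuation} if in addition $C(v)\cap\sX_m$ is an irreducible component of $\sX_m$. These are the notions of \cite{B+}, except that we keep the factor $q$.
\end{defn}

\begin{defn}
A {\it model} $(Y,\Delta)$ of $X$ is a projective birational morphism $\mu:Y\to X$, with $Y$ smooth, and a simple normal crossings (snc) divisor $\Delta=\sum_{i\in S}E_i$. We assume that all intersections of the $E_i$ are connected, which is achieved by blowing up strata.

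For $a\in\bN^S$ put $|a|=\{i\mid a_i>0\}$ and $E_a=\bigcap_{i\in|a|}E_i$. We call $a$ a {\it label} if $E_a\ne\emptyset$. Then $v_a$ denotes the monomial valuation at the generic point of $E_a$ with $v_a(E_i)=a_i$. It is divisorial if $a\neq0$.

A model is a {\it log resolution} of $(X,D,\Sigma)$ if $\mu$ is an isomorphism over $X\setminus D$, $\Delta=(\mu^*D)_{red}$, and $\mu^{-1}(\Sigma)$ is a union of components of $\Delta$. Write $\mu^*D=\sum N_iE_i$. The log resolution is {\it $m$-separating} if $N_i+N_{i'}>m$ whenever two distinct components $E_i,E_{i'}$ meet.
\end{defn}

\begin{defn}\label{defGraph}
Let $s,t$ be coordinates on $\bC^2$, and take a reduced curve germ at the origin with $\{t=0\}$ as one of its branches. Let $Z\to(\bC^2,0)$ be a non-empty sequence of point blowups after which the reduced total transform $B=\sum_kB_k$ is snc. The dual graph of $B$, weighted by the self-intersections of the exceptional curves, is a {\it wedge graph}.

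We write $B_0$ for the strict transform of $\{t=0\}$. The vertices given by exceptional curves are {\it compact}, and those given by the other branches are {\it legs}. Put $\tau_k=\ord_{B_k}t$. A {\it root} is a compact vertex $\rho$ with $\tau_\rho=1$.
\end{defn}

\begin{defn}\label{defTree}
Let $(Y,\Delta)$ be a model, and assign a label $a^k$ to each vertex $k$ of a wedge graph. For a compact vertex $j$, a {\it curve of type $j$} is a morphism $g:\bP^1\to E_{a^j}$, possibly constant, with image in a fiber of $\mu$, together with distinct points $q_k\in\bP^1$ indexed by the neighbors $k$ of $j$, such that
\begin{equation}\label{eqType}
g^*E_i=\sum_ka^k_i\,q_k\quad\text{for }i\notin|a^j|,\qquad\quad
\deg g^*\cO_Y(E_i)=a^j_i\,B_j^2+\sum_ka^k_i\quad\text{for }i\in|a^j|.
\end{equation}
The labelled graph is a {\it free tree} if, for every compact vertex $j$, the curves of type $j$ cover a dense Zariski open subset of $E_{a^j}$. It goes {\it from $v$ to $w$} if $v=v_{a^\rho}$ for some root $\rho$, and $w=v_{a^0}$.
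\end{defn}

\begin{thm}\label{thmMain}
Let $v\ne w$ be $m$-valuations of $(X,D,\Sigma)$. Then $C(v)\subset C(w)$ if and only if some $m$-separating log resolution carries a free tree without legs from $v$ to $w$. This resolution can be chosen to dominate any given one. In particular,
$$
\{\text{contact }m\text{-valuations}\}=\left\{\begin{array}{c}m\text{-valuations from which no free tree on an $m$-separating}\\ \text{log resolution goes to another $m$-valuation}\end{array}\right\}.
$$
\end{thm}

\begin{ex}
Let $D\subset\bC^n$, $n\ge3$, be the cone over a smooth hypersurface $\{f=0\}$ of degree $d<n$, and let $\Sigma=\{0\}$. On the blowup of the origin, $\Delta=E+\tilde D$. Take the wedge graph of a single blowup, with $a^1=(k,0)$ and $a^0=(k-1,d)$, where $k\ge2$. The curves of type $1$ are the lines in $E=\bP^{n-1}$ that meet $\{f=0\}$ in one point only. There is one through every $p$ with $f(p)\neq0$, since the identity $f(p+\lam u)=f(p)$ in $\lam$ imposes $d\le n-1$ equations on $u\in\bP^{n-1}$. So the tree is free. Thus $k\ord_E$ is not a contact $kd$-valuation, by Theorem \ref{thmGen} below, in agreement with \cite{LH}.
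\end{ex}

Next we let $m$ vary. Fix a log resolution $\mu_0:Y_0\to X$. Let $\Lambda$ be the set of its labels $a$ with $\mu_0(E_a)\subset\Sigma$, ordered coordinatewise, and put $N(a)=v_a(D)$. By \cite{ELM}, every irreducible component of $\sX_m$ is $C(v_a)\cap\sX_m$ for some $a\in\Lambda$ with $N(a)=m$. We say that $a\in\Lambda$ {\it moves on} a log resolution $Y$ if $Y$ carries a free tree from $v_a$ to another $N(a)$-valuation.

\begin{thm}\label{thmAll}
There is a log resolution $Y$ dominating $Y_0$ such that, for every $m\ge1$,
$$
\{\text{contact }m\text{-valuations}\}=\{v_a\mid a\in\Lambda,\ N(a)=m,\text{ and no }a'\in\Lambda\text{ with }a'\le a\text{ moves on }Y\}.
$$
Finitely many free trees on $Y$, independent of $m$, account for all the excluded labels.
\end{thm}

If one allows arbitrary models, the method also answers the generalized Nash problem on smooth varieties.

\begin{thm}\label{thmGen}
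Let $v\neq w$ be divisorial valuations on a smooth complex variety $X$. Then $C(v)\subset C(w)$ if and only if some model of $X$ carries a free tree from $v$ to $w$.
\end{thm}

The first inclusion in Theorem \ref{thmOld} (i) follows from Theorem \ref{thmMain} by a degree count, see Section \ref{secDlt}.

The resolution $Y$ comes from toroidalization, and we give no bound on its size. One would like to take $Y=Y_0$, if necessary after replacing free trees by some other configurations of curves. This is impossible.

\begin{thm}\label{thmEx}
Let $y=(y_1,y_2,y_3)$ and $z$ be coordinates on $\bC^4$. Let $Q(y)$, $G(y)$, $H(y,z)$ be general forms of degrees $2$, $8$, $16$. For $b\in\bC$ let $D_b$ be the germ at the origin defined by
$$
f_b=G\cdot(Q-bz^3)^2+H.
$$

(i) The germs $(\bC^4,D_b,0)$ have log resolutions $\mu_b$, which can be taken $m$-separating for any given $m$, for which the following are independent of $b$ up to isomorphism: the numbers $N_i$, the discrepancies, and the reduced fiber $\mu_b^{-1}(0)$ together with the restrictions to it of all the line bundles $\cO(E_i)$ and of their canonical sections.

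(ii) The $D_b$ are isolated singularities, all of the same embedded topological type.

(iii) The contact locus $\sX_{16}(\bC^4,D_b,0)$ has $19$ irreducible components if $b\ne0$, and $18$ if $b=0$.
\end{thm}

Products with affine spaces give non-isolated examples in every dimension $n>4$. We make no claim of this kind for $n=3$.

\smallskip

\noi{\bf Organization.}
Section \ref{secLog} collects what we need about logarithmic maps. In Section \ref{secSuf} we pass from free trees to inclusions of maximal divisorial sets. In Section \ref{secNec} we prove the converse, and with it Theorems \ref{thmMain} and \ref{thmGen}. Section \ref{secAll} contains the proof of Theorem \ref{thmAll}. In Section \ref{secDlt} we return to dlt valuations. In Section \ref{secEx} we prove Theorem \ref{thmEx}.

\section{Logarithmic maps}\label{secLog}

\subs{Notation.}
Let $(Y,\Delta=\sum E_i)$ be an snc pair with connected strata. We write $T^{\log}_Y=T_Y(-\log\Delta)$, and $e_i$ for the canonical section of $\cO_Y(E_i)$. A stratum $E_a$ is an snc pair, with boundary cut out by the $E_i$ with $i\notin|a|$. The complement of this boundary is $E_a^\circ$. Restriction of vector fields gives an exact sequence
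\begin{equation}\label{eqRes}
0\to\cO_{E_a}^{\,|a|}\to T_Y^{\log}|_{E_a}\to T^{\log}_{E_a}\to0.
\end{equation}

Let $P_a\to E_a^\circ$ be the complement of the coordinate hyperplanes in the vector bundle $\bigoplus_{i\in|a|}\cO_Y(E_i)|_{E_a^\circ}$. It is irreducible. Let $\Cont^a\subset\cL(Y)$ be the irreducible set of arcs with order $a_i$ along $E_i$ for all $i$. The {\it leading term} of $\gamma\in\Cont^a$ is the point of $P_a$ formed by $\gamma(0)$ and the coefficients of $t^{a_i}$ in $\gamma^*e_i$. If $Y$ is a model and $a\ne0$, then $C(v_a)$ is the closure of the image of $\Cont^a$. On a log resolution, \cite{ELM} gives
\begin{equation}\label{eqCodim}
\codim C(v_a)=\sum_ia_i\,(1+\ord_{E_i}K_{Y/X}).
\end{equation}

A morphism of snc pairs $\Phi:(W,\cB)\to(Y,\Delta)$ is {\it log smooth} if $\Phi^{-1}(\Delta)\subset\cB$ and $T_W^{\log}\to\Phi^*T_Y^{\log}$ is surjective. The {\it label} of a component $\cB_k$ of $\cB$ is $(\ord_{\cB_k}\Phi^*E_i)_i$.

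\begin{lemma}\label{lemMon}
Let $\Phi$ be log smooth, and let $\cB_k$ have label $a$. Then $\cB_k$ dominates $E_a$, and $\ord_{\cB_k}\circ\,\Phi^*=v_a$. If $a=0$, then $\cB_k\to Y$ is log smooth.
\end{lemma}
\begin{proof}
Near a general point of $\cB_k=\{u=0\}$, the equations of the $E_i$ with $i\in|a|$ pull back to $\lam_iu^{a_i}$ for some units $\lam_i$. Consider the map $(p,c)\mapsto(\Phi(p),(\lam_i(p)c^{a_i})_i)$ from an open subset of $\cB_k\times\bC^*$ to $P_a$. Its differential is the logarithmic differential of $\Phi$ with $du/u$ replaced by $dc/c$, so the map is dominant. Hence $\cB_k$ dominates $E_a$, and the $v_a$-initial form of a non-zero function has non-zero pullback. This gives the equality of valuations. If $a=0$, then $u\partial_u$ maps to zero along $\cB_k$, and the last claim follows from (\ref{eqRes}).
\end{proof}

\subs{Log maps.}\label{subsLogMap}
Let $T$ be a scheme or a formal scheme with line bundles $\cA_i$ and sections $\al_i$ of $\cA_i$, for $i\in S$. A {\it log map} $T\to Y$ is a morphism $g$ together with isomorphisms $\lam_i:\cA_i\to g^*\cO_Y(E_i)$ that send $\al_i$ to $g^*e_i$. If each $\al_i$ defines a Cartier divisor $A_i$, this is just a morphism with $g^*E_i=A_i$.

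Log maps are the sections of a morphism $\cP\to T$. Over a point of $E_a^\circ$, let $x_1,\dots,x_n$ be local coordinates with $E_i=\{x_i=0\}$ for $i\in|a|$. Then $\cP$ is given in $T\times Y\times(\bC^*)^{|a|}$ by the equations $x_i=\lam_i\al_i$, $i\in|a|$. The $\lam_i$ and the remaining $x_i$ are \'etale coordinates on $\cP$ over $T$. So $\cP\to T$ is smooth, and its relative tangent bundle is the pullback of $T_Y^{\log}$. In particular, a log map extends across any affine square-zero thickening with ideal $J$, and the extensions form a torsor under the sections of $g^*T_Y^{\log}\otimes J$.

\subs{Normal sheaves.}\label{subsNormal}
For a curve $(g,(q_k))$ satisfying (\ref{eqType}) put
$$
N_g=\coker\Big(T_{\bP^1}\big(-\textstyle\sum_kq_k\big)\to g^*T^{\log}_{E_{a^j}}\Big).
$$
The curves of type $j$ are parametrized by a countable disjoint union of schemes of finite type. So, if they cover a non-empty subset of $E_{a^j}$ that is open in the classical topology, then one irreducible family $\cH$ of them dominates $E_{a^j}$, and they cover a dense Zariski open subset.

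For a general member $h$ of a dominating family, $N_g$ is globally generated. Indeed, we can assume that $\cH$ is smooth. The differential of $\bP^1\times\cH\to E_{a^j}$ induces a map $T_h\cH\otimes\cO_{\bP^1}\to N_g$, which is generically surjective by generic smoothness. A coherent sheaf on $\bP^1$ that is generated by its sections at the generic point is globally generated.

\section{From trees to arcs}\label{secSuf}

\begin{prop}\label{propSuf}
Let $v,w$ be divisorial valuations. If a model of $X$ carries a free tree from $v$ to $w$, then $C(v)\subset C(w)$.
\end{prop}

We will glue curves of the various types to a log map from the exceptional curve of a surface, and then extend this map to a formal neighborhood. The extension can be obstructed if the surface is kept fixed, so the surface has to change along the way.

\subs{Extension.}
Let $\wh Z$ be the completion of a smooth surface along a connected snc curve $C$ whose components $B_j$ are isomorphic to $\bP^1$. Let $B=\sum B_k$ be an snc divisor on $\wh Z$, consisting of $C$ and of some formal discs. Let $L$ be one of the discs. Given labels $a^k$ of an snc pair $(Y,\Delta)$, put $A_i=\sum_ka^k_iB_k$. Log maps from subschemes of $\wh Z$ refer to the bundles $\cO(A_i)$ with their canonical sections.

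A {\it ladder} is a sequence of divisors
$$
F_0=C+L,\qquad F_{p+1}=F_p+B_{j(p)}\quad\text{with}\quad B_{j(p)}\subset C\ \text{ and }\ F_p\cdot B_{j(p)}\le1,
$$
in which every component of $C$ is added infinitely often.

Let $U\subset C$ be the complement of one smooth point of $B$ on each $B_j\subset C$. Let $U'\subset C$ be the complement of the singular points of $B$. These are affine and they cover $C$. A {\it regluing} $\wh Z'$ of $\wh Z$ is obtained by gluing $\wh Z|_U$ to $\wh Z|_{U'}$ by an automorphism $\theta$ of $\wh Z|_{U\cap U'}$ which is the identity on $U\cap U'$ and on its normal bundle. It contains $C+L$ and $B$, with the same intersection numbers.

\begin{lemma}\label{lemExt}
Suppose that a ladder exists. Let $g:C+L\to Y$ be a log map such that $N_{g|B_j}$ is globally generated for every $B_j\subset C$. Then $g$ extends to a log map $\wh Z'\to Y$ from some regluing. If $\wh Z=\bP^1\times\Spf\bC\llbracket z\rrbracket$, the regluing can be chosen to preserve $z$.
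\end{lemma}
\begin{proof}
By \ref{subsLogMap}, $g$ extends to log maps $\psi$ on $\wh Z|_U$ and $\psi'$ on $\wh Z|_{U'}$. Start with $\theta=\mathrm{id}$, and suppose that the log maps $\psi\circ\theta$ and $\psi'$ agree on $F_p$ over $U\cap U'$. Put $j=j(p)$ and $\cM=\cO_{B_j}(-F_p)$, so that $\deg\cM\ge-1$. The ideal of $F_p$ in $F_{p+1}$ is $\cM$, and its square is zero. So the difference of the two log maps on $F_{p+1}$ is a \v{C}ech cocycle $\delta$, with a class in
$$
H^1(B_j,g^*T_Y^{\log}\otimes\cM)\simeq H^1(B_j,g^*T^{\log}_{E_{a^j}}\otimes\cM).
$$
The isomorphism comes from (\ref{eqRes}) and $H^1(\cM)=0$. Global generation gives $H^1(N_{g|B_j}\otimes\cM)=0$. Hence the class of $\delta$ in the second group is that of $dg(\bar\xi)$, for a section $\bar\xi$ of $T_{B_j}\otimes\cM$ over $B_j\cap U\cap U'$.

Lift $\bar\xi$ to a section $\xi$ of $T_{\wh Z}(-\log B)\otimes\cO(-F_p)$ over $U\cap U'$, equal to zero on the other components. In the product case we take $\xi$ tangent to the fibers of $z$. The automorphism $\exp\xi$ is the identity modulo $\cO(-F_p)$, and it acts trivially on the normal bundle. Composing a log map with it changes nothing on $F_p$, and changes the log map on $F_{p+1}$ by the image of $\xi$ under the logarithmic differential. This image projects to $dg(\bar\xi)$. So after replacing $\theta$ by $\theta\circ\exp(\pm\xi)$, the cocycle $\delta$ is a coboundary. We can then correct $\psi$ and $\psi'$, without changing them on $F_p$, so that $\psi\circ\theta=\psi'$ on $F_{p+1}$.

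The coefficients of $F_p$ along $C$ tend to infinity, so $\psi$, $\psi'$ and $\theta$ converge.
\end{proof}

\subs{Leading terms of curves.}
Fix a compact vertex $j$ of a free tree, and put $\cN_j=\cO_{\bP^1}(B_j^2)$. For a curve of type $j$ let
$$
\cA_i=\cN_j^{\otimes a^j_i}\big(\textstyle\sum_ka^k_iq_k\big),
$$
with the zero section if $i\in|a^j|$ and the canonical section otherwise. Then (\ref{eqType}) says that $g$ underlies a log map. The isomorphism $\lam_i$ is unique if $i\notin|a^j|$, and unique up to a scalar otherwise.

A {\it framed curve} is a curve of type $j$ with a choice of the $\lam_i$ and, for each neighbor $k$, of non-zero vectors $u_k\in T_{q_k}\bP^1=\cO(q_k)|_{q_k}$ and $n_k\in\cN_j|_{q_k}$. Its leading term at $q_k$ is
$$
\ev_k=\Big(g(q_k),\ \big(\lam_i(n_k^{\otimes a^j_i}\otimes u_k^{\otimes a^k_i})\big)_{i\in|a^j+a^k|}\Big)\in P_{a^j+a^k}.
$$

\begin{lemma}\label{lemDom}
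There is an irreducible family $\cH_j$ of framed curves of type $j$, all with $N_g$ globally generated, such that $\ev_k:\cH_j\to P_{a^j+a^k}$ is dominant for every neighbor $k$.
\end{lemma}
\begin{proof}
Take an irreducible component of the scheme of framed curves whose members dominate $E_{a^j}$. By \ref{subsNormal}, it has a dense open subset $\cH_j$ which meets no other component and on which $N_g$ is globally generated. Fix $h\in\cH_j$ and a neighbor $k$.

Let $P'$ be obtained from $P_{a^j+a^k}$ by forgetting the coordinates indexed by $|a^j|$. Rescaling the $\lam_i$ with $i\in|a^j|$ preserves the component, and is transitive on the fibers over $P'$. So it is enough to show that $\cH_j\to P'$ is dominant. Choose a Zariski dense formal arc in $P'$ centered at the image of $h$.

We apply Lemma \ref{lemExt} with target the snc pair $E_{a^j}$. Take $\wh Z=\bP^1\times\Spf\bC\llbracket z\rrbracket$, give $C=\bP^1\times0$ the label $0$, and let the discs be the constant sections through the marked points, with $L$ the one through $q_k$. Using $u_k$, the chosen arc becomes a log map from $L$, and it agrees with $g$ at $q_k$. The divisors $F_p=L+(p+1)C$ form a ladder. The regluing $\wh Z'$ is a deformation of $\bP^1$ over $\bC\llbracket z\rrbracket$, hence is trivial, although the marked points may now move. We obtain a curve of type $j$ over $\bC\llbracket z\rrbracket$, with the vector $u_k$ along $L$. The rest of the framing is a point of a torus bundle, so it extends too. Thus the arc lifts to $\cH_j$.
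\end{proof}

\subs{Contraction.}
The next lemma uses a variant of Laufer's computation sequences.

\begin{lemma}\label{lemContr}
Let $B\subset Z$ be as in Definition \ref{defGraph}, let $C$ be the exceptional curve, and let $L$ be a leg attached to a root.

(i) A ladder exists.

(ii) For every regluing $\wh Z'$ one has $H^0(\wh Z',\cO)=\bC\llbracket s,t\rrbracket$, for functions $s,t$ such that $\Div(t)=\sum\tau_kB_k$, $s$ vanishes on $L$, and $t|_L$, $s|_{B_0}$ are uniformizers.
\end{lemma}
\begin{proof}
(i) The image of $L$ meets $\{t=0\}$ with multiplicity one, so we can assume that it is $\{s=0\}$. Then $H^0(\cO_Z)\to H^0(\cO_{F_0})=H^0(\cO_L)$ is surjective. Since $H^1(\cO_Z)=0$, we get $H^1(\cO_Z(-F_0))=0$.

Let $R>0$ be a divisor supported on $C$. The quotients $\cO_R$ and $\cO_R(-F_0)$ have no $H^1$ either. Hence $\chi(\cO_R)\ge1$ and $\chi(\cO_R)-F_0\cdot R\ge0$, and so
$$
(K_Z+F_0+R)\cdot R=-2\chi(\cO_R)+F_0\cdot R<0.
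$$
Thus some component $B_j$ of $R$ has $(K_Z+F_0+R)\cdot B_j\le-1$. By adjunction this means $(F_0+R-B_j)\cdot B_j\le1$. By induction on $R$, one can climb from $F_0$ to $F_0+R$ by steps as in a ladder. Take $R=\Div(t)-B_0$. Its support is $C$, and $R\cdot B_j\le0$ for all $B_j\subset C$. So the same steps can be repeated indefinitely.

(ii) Let $\Theta$ be the divisor of $s$ or of $t$ on $Z$. It is supported on $B$, so we can view it on $\wh Z'$. The bundle $\cO(\Theta)$ has degree zero on each component of the tree $C$, so it is trivial on $F_0$. A trivialization extends from $F_p$ to $F_{p+1}$, because $H^1(\cO_{B_{j(p)}}(-F_p))=0$. Hence there are functions $s,t$ on $\wh Z'$ with the same divisors as on $Z$. In particular they vanish on $C$, and $t|_L$, $s|_{B_0}$ are uniformizers.

Let $h\ne0$ be a function on $\wh Z'$ that vanishes on $L$, and let $c_j$ be its order along $B_j\subset C$. Then $(L+\sum c_jB_j)\cdot B_{j'}\le0$ for all $B_{j'}\subset C$. The divisor $L+\sum c_jB_j-\Div(s)$ has the same property and is supported on $C$. By negative definiteness it is effective, so $s$ divides $h$. Therefore every function can be written as $h_0(t)+sh_1$. Iterating gives its unique expansion in $\bC\llbracket s,t\rrbracket$.
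\end{proof}

\noi{\bf Proof of Proposition \ref{propSuf}.}
{\it Step 1: Matching leading terms.} Attach a new leg $\ell$, with label $0$, to the root $\rho$. This only adds a marked point, so the tree stays free. Orient the edges towards $\ell$, and let $j^+$ be the vertex following $j$.

We define dense open subsets $\Omega_j\subset P_{a^j+a^{j^+}}$ for the compact vertices, starting with those farthest from $\ell$. By Lemma \ref{lemDom}, the conditions $\ev_k\in\Omega_k$, for the compact $k$ with $k^+=j$, define a dense open subset of $\cH_j$. Its image under $\ev_{j^+}$ contains a dense open subset, which we take for $\Omega_j$.

Let $\gamma\in\Cont^{a^\rho}$ be a $\bC$-arc with leading term in $\Omega_\rho$. By construction there are $h_j\in\cH_j$ such that $\ev_\ell(h_\rho)$ is the leading term of $\gamma$, and $\ev_k(h_j)=\ev_j(h_k)$ for all adjacent compact vertices $j,k$.

{\it Step 2: Plumbing.} On the total space of $\cN_j$ choose coordinates $(x,x')$ near each marked point $q_k$ of $h_j$. We take $x$ pulled back from $\bP^1$ and $x'$ linear on the fibers, with $\partial_x=u_k$ and $\partial_{x'}=n_k$ at $q_k$. Glue neighborhoods of the zero sections, for adjacent compact vertices, by exchanging $x$ and $x'$. For non-compact $k$ let $B_k$ be the fiber over $q_k$. We get a smooth surface $Z$ and an snc divisor $B$ with the given weighted graph. By Castelnuovo's criterion, the union $C$ of the compact curves blows down to a smooth point. So $B\subset Z$ is as in Definition \ref{defGraph}.

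The restriction of $\cO_Z(A_i)$ to $B_j$ is the bundle $\cA_i$ used for $h_j$. At a node, $n_k^{\otimes a_i^j}\otimes u_k^{\otimes a_i^k}$ is the value of the local generator $x'^{-a_i^j}x^{-a_i^k}$, which is the same from both sides. Hence the equalities of leading terms say that the $h_j$ glue to a log map from $C$. Likewise $\gamma$, viewed as a map from $L=B_\ell$ with parameter $x'$, extends it to a log map from $C+L$.

{\it Step 3: The wedge.} By Lemmas \ref{lemExt} and \ref{lemContr}, this log map extends to $\psi:\wh Z'\to Y$ with $\psi^*E_i=A_i$. The composition $\mu\circ\psi$ sends $C$ to a point. So it factors through a morphism
$$
\Spec\bC\llbracket s,t\rrbracket\to X,
$$
that is, an arc in $\cL(X)$ with parameter $s$. After a change of the parameter $t$, its closed point is $\mu\circ\gamma$. The completion of $\wh Z'$ at the generic point of the disc $B_0$ has ring $\bC(\!(s)\!)\llbracket t\rrbracket$, and $\psi^*E_i$ has order $a^0_i$ there. So the generic point of this arc in $\cL(X)$ lies in the image of $\Cont^{a^0}$. Hence $\mu\circ\gamma\in C(w)$. The arcs $\gamma$ as in Step 1 are dense in $\Cont^{a^\rho}$, so $C(v)\subset C(w)$.
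$\hfill\Box$

\section{From arcs to trees}\label{secNec}

\subs{Families of wedges.}
The curves obtained by resolving a wedge on a given model need not move. To make them move, we put the wedges in an algebraic family and toroidalize the family.

\begin{defn}
A {\it family of wedges from $v$ to $w$} consists of a variety $W$, a smooth morphism $(s,t):W\to\bA^2$, and a morphism $\Phi:W\to X$, such that:

(a) $\{s=0\}$, $\{t=0\}$ and $O=\{s=t=0\}$ are non-empty and irreducible;

(b) $\Phi$ is smooth on $\{t\ne0\}$;

(c) $w=\ord_{\{t=0\}}\circ\,\Phi^*$ and $v=\ord_O\circ\,(\Phi|_{\{s=0\}})^*$.

\noi We freely shrink $W$ around the generic point of $O$.
\end{defn}

\begin{lemma}\label{lemFam}
If $C(v)\subsetneq C(w)$, there is a family of wedges from $v$ to $w$.
\end{lemma}
\begin{proof}
We can assume that $X$ is affine, with an \'etale morphism $x:X\to\bA^n$. Write $v=q\ord_E$. Choose $h_0,\dots,h_r\in\cO(X)\setminus 0$ such that $\Spec\bC[h_1/h_0,\dots,h_r/h_0]$ is a chart of a smooth birational model, on which $E$ is defined by $h_1/h_0$. If $l\ge\max v(h_i)$, then the $l$-jet of the generic arc of $C(v)$ determines the leading terms of the $h_i$. So any arc, over any field, whose $l$-jet is the generic point of $V_v=\pi_l(C(v))$ lifts to this chart, with center the generic point of $E$ and order $q$ along $E$. Such an arc induces $v$. Fix $l$ for which this holds for both $v$ and $w$, and for which $C(v)$, $C(w)$ are the cylinders over the closed sets $V_v\subsetneq V_w$.

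The normalized blowup of $V_w$ along $V_v$ has an open subset $T$ with a smooth morphism $s:T\to\bA^1$, such that $\{s=0\}$ is irreducible and dominates $V_v$. A point $p\in T$ gives an $l$-jet, whose coordinates are polynomials $x_p(t)$ of degree $\le l$. Consider
$$
T\times\bA^n\times\bA^1\to\bA^n,\qquad(p,u,t)\mapsto x_p(t)+t^{l+1}u,
$$
which is smooth on $\{t\ne0\}$. Its fiber product with $X$ is \'etale over $T\times\bA^n\times\bA^1$, and the centers of the jets give a section over $\{t=0\}$. Let $O$ be the part of this section where $s=0$, and let $W$ be a small neighborhood of the generic point of $O$. Then (a) and (b) hold, and (c) follows from the choice of $l$.
\end{proof}

\begin{defn}
A model $(Y,\Delta)$ is {\it adapted} to a family of wedges if, after shrinking $W$, there are an snc pair $(W',\cB)$ and a proper birational morphism $W'\to W$ such that $\cB$ contains the preimage of $\{st=0\}$, and $\Phi$ lifts to a log smooth morphism $\Phi':(W',\cB)\to(Y,\Delta)$.
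\end{defn}

A smooth projective toroidal modification of an adapted model is adapted. To see this, pull back the subdivision to the cone complex of $(W',\cB)$ and refine it to a regular one, see \cite{KKMS}. Toroidal modifications do not change logarithmic tangent bundles.

\begin{lemma}\label{lemSlice}
A model adapted to a family of wedges from $v$ to $w$ carries a free tree from $v$ to $w$. If the model is a log resolution and $v(D)=w(D)$, then the tree can be taken without legs.
\end{lemma}
\begin{proof}
If $W'\to W$ is an isomorphism at the generic point of $O$, we first blow up the stratum $O$. Complete $s,t$ to \'etale coordinates $(s,t,z_1,\dots,z_c)$ near that point. For general $o\in O$, the fiber of $z=(z_1,\dots,z_c)$ through $o$ is a smooth surface germ with coordinates $s,t$. By generic smoothness, its preimage $Z\subset W'$ is a smooth surface transversal to all strata of $\cB$. It is proper and birational over the germ, so it is obtained by point blowups. Thus $B=\cB\cap Z$ defines a wedge graph. We give each $B_k$ the label of the component $\cB_k$ of $\cB$ that contains it. Then $\Phi'^*E_i|_Z=\sum_ka^k_iB_k$.

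It follows that each compact $B_j$ is a curve of type $j$. The same holds for its deformations in the nearby fibers of $z$, and these fill a classical open subset of $\cB_j$. By Lemma \ref{lemMon} and \ref{subsNormal}, the tree is free. Lemma \ref{lemMon} also gives $v_{a^0}=w$.

The strict transform $\cB_\ell$ of $\{s=0\}$ dominates $Y$, so it has label $0$ and is log smooth over $Y$. The leg $B_\ell$ meets one compact curve $B_\rho$, and $\tau_\rho=\Div(t)\cdot B_\ell=1$. The birational morphism $\cB_\ell\to\{s=0\}$ is an isomorphism at the generic point of $O$, and it identifies $O$ with a boundary component of $\cB_\ell$ with label $a^\rho$. Applying Lemma \ref{lemMon} to $\cB_\ell\to Y$, we get $v_{a^\rho}=v$.

If $v(D)=w(D)=m$, then $\Phi^*D=m\{t=0\}$ near the generic point of $O$. On a log resolution this forces all legs to have label $0$, and such legs can be erased.
\end{proof}

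\subs{Adapted models.}
We use weak toroidalization in the following form.

\begin{thm}\label{thmTor} (\cite{AK}, \cite[Theorem 1.1]{ADK})
Let $M\to Y_0$ be a dominant morphism of complex varieties, and let $M^\circ\subset M$ be a dense open subset. There are snc pairs $(M',\cB')$, $(Y,\Delta)$ and projective birational morphisms $M'\to M$, $Y\to Y_0$, such that $M'\setminus\cB'$ maps to $M^\circ$ by an open embedding, and the induced map $(M',\cB')\to(Y,\Delta)$ is a toroidal, hence log smooth, morphism.
\end{thm}

\begin{prop}\label{propModel}
Given a model $(Y_0,\Delta_0)$ and finitely many families of wedges, there is a model $(Y,\Delta)$ dominating $Y_0$ and adapted to all the families, such that $Y\setminus\Delta$ maps to $Y_0\setminus\Delta_0$ by an open embedding.
\end{prop}
\begin{proof}
We can assume that the families $W_r$ are affine and, after multiplying them by affine spaces, that they all have dimension $n+e-1$. Let $W_r^*$ be the closure of the graph of $W_r\dashrightarrow Y_0$. It is proper and birational over $W_r$. Embed it as an open subset of a variety $\ol W_r$ projective over $Y_0$.

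By the primitive element theorem, the $\ol W_r$ are birational over $Y_0$ to distinct hypersurfaces $V_r\subset Y_0\times\bP^e$. Choose proper closed subschemes $V_r'\subset V_r$ such that the blowup of $V_r$ along $V_r'$ maps to $\ol W_r$, and $V_r\setminus V_r'$ maps into $W_r^*\cap\{st\ne0\}$. Let $M$ be the blowup of $Y_0\times\bP^e$ along the product of the ideals of the $V_r'$. Apply Theorem \ref{thmTor} to $M\to Y_0$, with $M^\circ$ the complement of the $V_r$ in $(Y_0\setminus\Delta_0)\times\bP^e$. By a further toroidal modification we can assume that the strata of $\Delta$ are connected.

The strict transform of $V_r$ in $M'$ is a component of $\cB'$ that dominates $Y$. By Lemma \ref{lemMon} it is log smooth over $Y$. It is proper and birational over $\ol W_r$. Its boundary contains the preimage of $V_r'$, because the preimage of $V_r'$ in $M'$ is a union of other components of $\cB'$. Restricting over $W_r^*$, we see that $(Y,\Delta)$ is adapted to $W_r$.

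The morphism $M'\to Y$ is proper and surjective, and over $Y\setminus\Delta$ the divisor $\cB'$ is relatively snc. So $M'\setminus\cB'\to Y\setminus\Delta$ is smooth and surjective. Also $M'\setminus\cB'$ is smooth over $Y_0\setminus\Delta_0$. Hence $Y\setminus\Delta$ maps to $Y_0\setminus\Delta_0$ by a smooth birational morphism, that is, by an open embedding.
\end{proof}

This model can have boundary and exceptional divisors over $X\setminus D$. We show that they can be removed when the order of contact with $D$ is constant in the families.

\begin{prop}\label{propRes}
Let $Y_0$ be a log resolution of $(X,D,\Sigma)$. Given finitely many families of wedges, from $v_r$ to $w_r$ with $v_r(D)=w_r(D)>0$, there is a log resolution dominating $Y_0$ and adapted to all of them. It can be taken $m$-separating for any given $m$.
\end{prop}
\begin{proof}
Start with $(Y,\Delta)$ as in Proposition \ref{propModel}. The preimage of $D$ is contained in $\Delta$. We call a component of $\Delta$ or of $\cB$ {\it vertical} if it lies over $D$, and {\it horizontal} otherwise.

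For each family we shrink $W$ so that $\Phi^{-1}(D)=\{t=0\}$, and so that all exceptional divisors of $W'\to W$ and all strata of $\cB$ of codimension $\ge2$ have image $O$. Then no three components of $\cB$ meet, and therefore no two horizontal ones meet. A horizontal component is the strict transform of a divisor of $W$, and $\Phi$ is smooth at its generic point. So the valuation that it induces on $X$ is trivial, or is the order along a prime divisor of $X$ not contained in $D$. By Lemma \ref{lemMon}, its label is either $0$ or the basis vector $\mathbf e_i$ of a horizontal non-exceptional component $E_i$.

{\it Step 1: We arrange that the labels of vertical components involve only vertical $E_i$.} Each stratum of $\cB$ in an intersection $\cB_j\cap\cB_k$ gives a quadrant, which maps linearly onto the cone $\langle a^j,a^k\rangle$. Take a regular projective subdivision of the cone complex of $(Y,\Delta)$ in which all these cones, for all the families, are unions of cones. Pull it back to the quadrants and make it regular, without subdividing the cones that are already regular.

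If $\cB_j$ and $\cB_k$ are both vertical, then the order along $D$ is positive on $\langle a^j,a^k\rangle\setminus0$, so all rays in this cone are vertical. The same holds if $\cB_j$ is vertical and $a^k=0$. Suppose that $\cB_j$ is vertical and $\cB_k$ is horizontal with $a^k=\mathbf e_i$. Then $\mathbf e_i$ spans the only horizontal ray in $\langle a^j,\mathbf e_i\rangle$. Let $\langle\mathbf e,\mathbf e_i\rangle$ be the adjacent two-dimensional cone of the subdivision. It is regular, so $a^j=c\,\mathbf e-c'\mathbf e_i$ with integers $c>0$ and $c'\ge0$. Its preimage in the quadrant is $\langle(1,c'),(0,1)\rangle$, which is regular. Hence no new label lies in its interior. This proves the claim.

{\it Step 2: We drop the horizontal boundary.} By Step 1, the pullback of the horizontal part of $\Delta$ is a reduced sum of disjoint horizontal components of $\cB$. Remove these from $\cB$, and remove the horizontal part from $\Delta$. The morphism $\Phi'$ remains log smooth. Indeed, near a removed component $\cB_k$ with label $\mathbf e_i$, the two logarithmic tangent sheaves grow by the quotients $\cO_{\cB_k}(\cB_k)$ and $\Phi'^*\cO_{E_i}(E_i)$, and the differential identifies these.

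{\it Step 3: We change the model away from the image of $\Phi'$.} Let $Y^\circ\subset Y$ be the complement of the horizontal exceptional divisors. These divisors were components of $\Delta$, by the last assertion of Proposition \ref{propModel}. They occur in no label, so $\Phi'(W')\subset Y^\circ$.

Since $Y_0$ is smooth, $Y$ is the blowup of an ideal $\fb\subset\cO_{Y_0}$ such that $\fb\cO_Y$ defines an exceptional divisor. On $Y^\circ$ this divisor lies over $D$. So if $I\subset\cO_{Y_0}$ is a high power of the ideal of the pullback of $D$, then $I\cO_{Y^\circ}\subset\fb\cO_{Y^\circ}$. The blowups of $\fb$ and of $\fb+I$ have isomorphic open subsets on which the pullback of $I$ is contained in that of $\fb$, by the universal property. Hence $Y^\circ$ is an open subset of the blowup of $\fb+I$, and this blowup is an isomorphism over $X\setminus D$.

Take a projective log resolution of this blowup, and of the preimage of $D$, which is an isomorphism over the snc locus \cite[Theorem 10.45]{K13}. It contains $Y^\circ$. Blow up strata to make all intersections connected, and then to make the resolution $m$-separating \cite[Lemma 2.9]{BFLN}. The result is adapted to all the families, by Step 2.
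\end{proof}

\noi{\bf Proof of Theorem \ref{thmGen}.}
One direction is Proposition \ref{propSuf}. The other follows from Lemma \ref{lemFam}, Proposition \ref{propModel} and Lemma \ref{lemSlice}.
$\hfill\Box$

\medskip

\noi{\bf Proof of Theorem \ref{thmMain}.}
The equivalence is proved in the same way, with Proposition \ref{propRes} in place of Proposition \ref{propModel}. Every irreducible component of $\sX_m$ comes from an $m$-valuation. So an $m$-valuation $v$ is not a contact $m$-valuation if and only if $C(v)\subset C(w)$ for another $m$-valuation $w$. This gives the last claim.
$\hfill\Box$

\section{All orders of contact at once}\label{secAll}

We keep the log resolution $\mu_0:Y_0\to X$ and the set $\Lambda$ from \ref{subsDet}. Let $\Lambda'\subset\Lambda$ consist of the labels $a$ for which $v_a$ is not a contact $N(a)$-valuation.

\begin{lemma}\label{lemIdeal}
If $a'\in\Lambda'$ and $a\ge a'$ is a label, then $a\in\Lambda'$.
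\end{lemma}
\begin{proof}
Clearly $a\in\Lambda$. Write $a=a'+a''$ with $a''\ne0$, and put $m'=N(a')$, $m''=N(a'')$, $m=m'+m''$. There is an $m'$-valuation $w$ with $C(v_{a'})\subsetneq C(w)$. Replacing $X$ by an open subset that meets $\mu_0(E_a)$, we can assume that $X$ is affine and that $D=\Div(f)$. Fix $l\gg0$.

Let $J\to\bA^1$ be the scheme whose fiber over $\eps$ parametrizes the morphisms
$$
\Spec\bC[t]/(t^l(t-\eps)^l)\to X.
$$
Its fiber over $0$ is $\cL_{2l-1}(X)$, and over $\bC^*$ it is $\bC^*\times\cL_{l-1}(X)\times\cL_{l-1}(X)$. Let $K\subset J$ be the closure of the irreducible set
$$
\bC^*\times\pi_{l-1}(C(w))\times\pi_{l-1}(C(v_{a''})).
$$
Every irreducible component of the fiber $K_0\subset\cL_{2l-1}(X)$ has codimension
$$
\codim C(w)+\codim C(v_{a''})<\codim C(v_{a'})+\codim C(v_{a''})=\codim C(v_a),
$$
where the equality is (\ref{eqCodim}). On $K$ the pullback of $f$ is divisible by $t^{m'}(t-\eps)^{m''}$, and the point $t=0$ maps to $\Sigma$, because both conditions are closed. So the jets in $K_0$ are centered in $\Sigma$ and have order $\ge m$ along $D$.

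We claim that $K_0$ contains $\pi_{2l-1}(C(v_a))$. Take an arc in $\Cont^a$. Without changing its $(2l-1)$-jet, we can assume that it is polynomial in local analytic coordinates, with $x_i=t^{a_i}u_i(t)$ and $u_i(0)\ne0$ for $i\in|a|$. Replace these coordinates by $t^{a_i'}(t-\eps)^{a_i''}u_i(t)$ and keep the others. For small $\eps\ne0$, the germs of the new curve at $t=0$ and at $t=\eps$ lie in $\Cont^{a'}$ and $\Cont^{a''}$. So its image in $X$ gives a point of $K$. Letting $\eps\to0$ proves the claim.

Thus $C(v_a)$ is strictly contained in the cylinder over a component of $K_0$. The open subset of this cylinder where the order along $D$ equals $m$ is irreducible, lies in $\sX_m$, and strictly contains $C(v_a)\cap\sX_m$.
\end{proof}

\noi{\bf Proof of Theorem \ref{thmAll}.}
By Dickson's lemma, $\Lambda'\subset\bN^S$ has finitely many minimal elements. For each minimal $a'$ choose an $N(a')$-valuation $w$ with $C(v_{a'})\subsetneq C(w)$, and a family of wedges from $v_{a'}$ to $w$. By Proposition \ref{propRes}, one log resolution $Y$ is adapted to all these families. By Lemma \ref{lemSlice}, every minimal element of $\Lambda'$ moves on $Y$. So every $a\in\Lambda'$ lies above one of finitely many labels that move on $Y$. Conversely, if $a'\le a$ moves on $Y$, then $a'\in\Lambda'$ by Proposition \ref{propSuf}, and $a\in\Lambda'$ by Lemma \ref{lemIdeal}.
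$\hfill\Box$

\section{Dlt valuations}\label{secDlt}

\begin{prop}\label{propDlt}
Let $(Y,\Delta)$ be a model, and let $\kappa_i\in\bQ$ be such that $K_Y+\Delta-\sum\kappa_iE_i$ is nef over $X$. Put $\kappa(a)=\sum\kappa_ia_i$. If $\rho$ is a root of a free tree without legs and $a^\rho\ne a^0$, then $\kappa(a^\rho)>\kappa(a^0)$.
\end{prop}
\begin{proof}
This time we orient the tree towards the vertex $0$. Let $j^+$ be the vertex following $j$, and call $k$ a child of $j$ if $k^+=j$. For a function $\phi$ on the vertices put $\partial_j\phi=\tau_{j^+}\phi_j-\tau_j\phi_{j^+}$. Since $\sum_k\tau_kB_k\cdot B_j=0$ for compact $j$,
\begin{equation}\label{eqLap}
\tau_j\sum_k\phi_kB_k\cdot B_j=\sum_{k^+=j}\partial_k\phi-\partial_j\phi.
\end{equation}

Let $\delta_k$ be the log discrepancy of $B_k$ with respect to $(\bC^2,\{t=0\})$. Blowing up a smooth point of the total transform on $B_j$ creates a child $k$ with $\partial_k\delta=\tau_j$. Blowing up a node splits an edge into two edges with the same value of $\partial\delta$, and the new vertex has a larger $\tau$. So $0<\partial_k\delta\le\tau_{k^+}$ for all compact $k$. Adjunction and (\ref{eqLap}) give
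\begin{equation}\label{eqDelta}
\partial_j\delta=\tau_j+\sum_{k^+=j}(\partial_k\delta-\tau_j).
\end{equation}

For each compact $j$ choose a curve $g_j$ of type $j$ with globally generated normal sheaf. Call $j$ active if $g_j$ is non-constant or $j$ has an active child. If $j$ is not active, then $a^j/\tau_j=a^{j^+}/\tau_{j^+}$, by (\ref{eqType}), (\ref{eqLap}) and induction from the leaves.

Let $j$ be active, with $c$ active children. We claim that $\deg g_j^*(K_Y+\Delta)\le c-1$. This is clear if $g_j$ is constant. Otherwise, $g_j$ meets the boundary of $E_{a^j}$ at most at the $c+1$ points indexed by $j^+$ and the active children. So $g_j^*T^{\log}_{E_{a^j}}$ contains a line bundle of degree $1-c$ whose cokernel is a quotient of $N_{g_j}$. The claim follows by adjunction.

Put $\phi_k=\kappa(a^k)$. By nefness, $\sum_k\phi_kB_k\cdot B_j\le c-1$. By (\ref{eqLap}), (\ref{eqDelta}) and induction from the leaves,
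$$
\partial_j\phi\ \ge\ \tau_j+\sum_{k^+=j,\ k\text{ active}}(\partial_k\phi-\tau_j)\ \ge\ \tau_j+\sum_{k^+=j}(\partial_k\delta-\tau_j)=\partial_j\delta>0.
$$
So $\phi/\tau$ does not increase along the path from $\rho$ to $0$, and it drops after each active vertex. The path contains an active vertex, because $a^\rho\ne a^0$ and $\tau_\rho=\tau_0=1$.
\end{proof}

Suppose that $D$ is reduced, and let $v$ be an $m$-valuation given by a divisor on a dlt modification $(Y',\Delta')$ of $(X,D)$. If $v$ were not a contact $m$-valuation, Theorem \ref{thmMain} would give a free tree from $v$ to some $w\ne v$ on a log resolution dominating $Y'$. Take for $\kappa_i\ge0$ the log discrepancies with respect to $(Y',\Delta')$. Then $0=\kappa(a^\rho)>\kappa(a^0)\ge0$, a contradiction. This recovers the first inclusion in Theorem \ref{thmOld} (i).

\section{An equisingular family}\label{secEx}

In this section we prove Theorem \ref{thmEx}. Put $Q_b=Q-bz^3$. The curves $\{Q=0\}$ and $\{G=0\}$ in $\bP^2$ are smooth, and they meet transversally in $16$ points.

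\subs{The resolutions.}
Blow up the origin, with exceptional divisor $F_1$, and then the point $\{y=0\}$ of $F_1$, with exceptional divisor $F_4$. Next blow up $F_1\cap F_4$ to get $F_3$, and $F_1\cap F_3$ to get $F_2$. Call the result $Y_1$. Its exceptional divisors form a chain $F_1,F_2,F_3,F_4$. The first three are $\bP^1$-bundles over $\bP^2$ by means of $[y]$. The orders of vanishing are:
$$
\begin{array}{c|cccc}
 & F_1&F_2&F_3&F_4\\ \hline
y_i&1&4&3&2\\
z&1&3&2&1\\
Q&2&8&6&4\\
z^3&3&9&6&3\\
GQ_b^2&12&48&36&\ge22\\
H&16&48&32&16
\end{array}
$$
The strict transform $\tilde H$ of $\{H=0\}$ meets no exceptional divisor other than $F_1$. Put $\varphi_b=GQ_b^2/H$, so that $f_b=H(1+\varphi_b)$. We examine three parts of the exceptional locus.

Near $F_3\cup F_4$ the function $\varphi_b$ is regular, and it vanishes on $F_3\cup F_4$. So the strict transform of $D_b$ does not meet these divisors.

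On the $\bC^*$-bundle $F_2\setminus(F_1\cup F_3)$, the function $\varphi_b$ restricts to a constant multiple of $GQ^2/z^{16}$, independent of $b$. It is homogeneous of degree $4$ along the fibers. So the strict transform $\{\varphi_b=-1\}$ is smooth there, and transversal to $F_2$.

Near $F_1$, the strict transform $\tilde Q_b$ of $\{Q_b=0\}$ is defined by the section $Q_b$ of $\cO(-2F_1-8F_2)$. By the table, the restriction of this section to $F_1+F_2$ does not depend on $b$. The strict transform $\tilde G$ of $\{G=0\}$ and the divisor $\tilde Q_b$ cut on $F_1$ the preimages of the two plane curves. Hence $F_1+F_2+\tilde G+\tilde Q_b$ is snc near $F_1$, and $\tilde H$ is transversal to its strata by Bertini's theorem. There
$$
\Div(\varphi_b)=\tilde G+2\tilde Q_b-4F_1-\tilde H.
$$
Choose a sequence of blowups of strata over $F_1$, the same for all $b$, which makes the ideal $\cO(-\tilde G-2\tilde Q_b)+\cO(-4F_1)$ invertible. Let $\mu_b:Y_b\to\bC^4$ be the resulting morphism.

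Over $F_1$, the strict transform $\tilde D_b\subset Y_b$ is locally given by $m_1+m_2h=0$. Here $h$ is an equation of $\tilde H$, and $m_1,m_2$ are monomials in the boundary coordinates, up to units, with no common zero. So $m_2$ is a unit along $\tilde D_b$. At a point of $\tilde D_b$ where $h=0$, the differential of $m_1/m_2+h$, as a logarithmic form, equals $dh\ne0$. At a point where $h\neq0$, the divisor $\tilde D_b$ is $\{\varphi_b=-1\}$. The logarithmic form $d\varphi_b/\varphi_b$ does not vanish there, since it has residue $-4$ along $F_1$ and blowups of strata preserve logarithmic cotangent bundles. In both cases $\tilde D_b$ is smooth and transversal to all strata.

Hence, near the origin, the total transform of $D_b$ under $\mu_b$ has snc support, and $\mu_b$ is an isomorphism away from the origin.

\medskip

\noi{\bf Proof of Theorem \ref{thmEx}.}
(i) The blowup of the transversal intersection of divisors, given by sections $\al_i$ of line bundles $\cA_i$, is the subvariety of the projectivization of $\bigoplus\cA_i$ where $(\al_i)_i$ lies on the tautological line. So its restriction over a closed subscheme depends only on the restrictions of the pairs $(\cA_i,\al_i)$ to that subscheme. The same holds for the bundles and sections of the exceptional divisor and of the strict transforms of the given divisors.

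Near $F_1$, the pairs defining $F_1,F_2,\tilde G,\tilde Q_b,\tilde H$ have restrictions to $F_1+F_2$ that are independent of $b$. The two terms of $f_b$ are sections of the fixed bundle $\cO(-12F_1-48F_2)$, and they are monomials in these five sections. Therefore the reduced fiber $\mu_b^{-1}(0)$, the pairs defining the exceptional divisors, and the section $m_1+m_2h$ defining $\tilde D_b$ are independent of $b$ over a neighborhood of $F_1$ in the exceptional locus. Away from $F_1$ nothing is blown up. There $\tilde D_b$ is defined by the section $f_b$ of $\cO(-48F_2-32F_3-16F_4)$. Its restriction to $F_2+F_3+F_4$ is independent of $b$, because $f_b-f_0$ has orders at least $49,36,22$ along these divisors. The identifications agree on the overlap.

The multiplicities and the discrepancies are determined by the sequence of blowups. Further blowups of strata, which make the intersections connected and the resolution $m$-separating, preserve these properties for the same reason.

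(ii) The singularities are isolated, since $\tilde D_b$ is smooth and $\mu_b$ is an isomorphism away from the origin. By (i) and A'Campo's formula \cite{AC}, the Milnor number of $f_b$ is constant. By L\^e-Ramanujam \cite{LeR}, which applies in four variables, so is the embedded topological type.

(iii) Write an arc through the origin as $y=y't+y''t^2+\cdots$ and $z=z't+\cdots$. All codimensions below are taken in the space of such arcs. We have $\ord H\ge16$, $\ord G\ge8$, and
$$
Q_b=Q(y')\,t^2+\big(dQ_{y'}(y'')-bz'^3\big)\,t^3+\cdots.
$$
So $\ord f_b\ge16$ if and only if $\ord G+2\ord Q_b\ge16$. This locus is the union of the following sets:
\begin{align*}
A_b&=\{y'\ne0,\ \ Q(y')=0,\ \ dQ_{y'}(y'')=bz'^3\},\\
A'&=\{y'\ne0,\ \ Q(y')=G(y')=0,\ \ dG_{y'}(y'')=0\},\\
A''&=\{y'\ne0,\ \ \ord G\ge12\},\\
V&=\{y'=0\}.
\end{align*}
The set $A_b$ is irreducible of codimension $2$. The set $A'$ has $16$ irreducible components, of codimension $3$. The set $A''$ is irreducible of codimension $4$, since it is defined by the $3$-jet of $y/t$ lying on the smooth punctured cone $\{G=0\}$. The general arcs of these sets have $\ord Q_b=4,3,2$, respectively. For $A'$ this uses that $dQ_{y'}$ and $dG_{y'}$ are independent. So none of these $18$ irreducible sets lies in the closure of another, and none lies in $V$.

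The set $V=C(\ord_{F_4})$ is irreducible of codimension $3$. It is therefore a further component if and only if it is not contained in the closure of $A_b$. If $b\ne0$, then $\ol{A_b}\cap V\subset\{z'=0\}$, so $V$ is a component. If $b=0$, then $A_0\cup V$ is defined by the two equations $Q(y')=dQ_{y'}(y'')=0$. All its components have codimension at most $2$, so $V\subset\ol{A_0}$.

Finally, each of the $19$ irreducible sets contains arcs with $\ord(GQ_b^2)>16$ and $H(y',z')\ne0$. Hence each of them meets the open subset $\sX_{16}$ of $\{\ord f_b\ge16\}$. So $\sX_{16}$ has $19$ components if $b\ne0$ and $18$ if $b=0$, and $\ord_{F_4}$ is a contact $16$-valuation exactly when $b\ne0$.
$\hfill\Box$

\end{document}
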